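\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\numberwithin{equation}{subsection}

\newenvironment{theorem}{\par\bigskip\noindent\refstepcounter{equation}{\bf Theorem \theequation.}\em}{\em\par\bigskip\noindent}
\newenvironment{proposition}{\par\bigskip\noindent\refstepcounter{equation}{\bf Proposition \theequation.}\em}{\em\par\bigskip\noindent}
\newenvironment{lemma}{\par\bigskip\noindent\refstepcounter{equation}{\bf Lemma \theequation.}\em}{\em\par\bigskip\noindent}
\newenvironment{remark}{\par\bigskip\noindent\refstepcounter{equation}{\bf Remark \theequation.}}{\par\bigskip\noindent}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\qed}{\hfill$\square$\par\bigskip}
\def\ga{\gamma}
\def\Ga{\Gamma}

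\begin{document}

\title{Conjugacy rigidity for locally symmetric spaces of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, apart from three exceptional types, a compact locally symmetric space of nonpositive curvature and of any rank is determined among all Riemannian manifolds by the $C^0$ conjugacy class of its geodesic flow. If it has no Euclidean factor it is also determined by its marked length spectrum among manifolds without conjugate points. Both results come from a sharp extension theorem for Lipschitz maps into symmetric spaces.
\end{abstract}

\setcounter{section}{1}
\setcounter{subsection}{0}

\subsection{Introduction}

A {\it $C^0$ conjugacy} between the geodesic flows of Riemannian manifolds $N'$ and $N$ is a homeomorphism $F:S^1N'\to S^1N$ of unit sphere bundles that carries the one flow to the other, preserving time.

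Call a simply connected symmetric space $X$ of nonpositive curvature {\it admissible} if none of its de Rham factors is the symmetric space of $E_{6(-14)}$, $E_{7(-25)}$ or $E_{8(-24)}$. Thus Euclidean spaces, all spaces of rank one, the spaces of all classical groups and of all complex groups, and all products of these with any scalings are admissible. Our main result is:

\begin{theorem}
\label{main}
Let $N$ be a compact manifold of dimension $n\geq 3$ whose universal cover is an admissible symmetric space. Then every compact Riemannian manifold $N'$ whose geodesic flow is $C^0$ conjugate to that of $N$ is isometric to $N$.
\end{theorem}

Nothing is assumed about the curvature or the volume of $N'$.

Which compact manifolds are determined by their geodesic flows? The Zoll metrics show that not all are. Surfaces of nonpositive curvature are, by \cite{C-F-F}, which builds on \cite{O} and \cite{Cr1}. In higher dimensions the known results are of two kinds. In the first kind both manifolds are assumed to have nonpositive curvature. This is the setting of \cite{C-E-K}, for rank at least two, and of Croke's theorem on graph manifolds \cite{Cr3}, which was the starting point of this paper. In the second kind the curvature of $N'$ is unrestricted, but the conjugacy is assumed to be $C^1$. Such results are known when $N$ is flat \cite{Cr2}, has a parallel vector field \cite{C-K}, or is locally symmetric of negative curvature \cite{B-C-G}. The last of these rests on the minimal entropy theorem, which has been extended to certain products of rank one spaces in \cite{Co-Fa} and \cite{M}. We know of no published result of the second kind for an irreducible symmetric space of higher rank, such as $SL(3,\R)/SO(3)$, even for smooth conjugacies.

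A closely related problem \cite{B-K} asks whether the metric is determined by the marked length spectrum $L$, where $L(\ga)$ is the length of the shortest loop in the free homotopy class $\ga$. For locally symmetric spaces of negative curvature this holds among negatively curved manifolds \cite{H}, and for general negatively curved metrics it holds locally \cite{G-L}. We prove:

\begin{theorem}
\label{mls}
Let $N$ be a compact manifold whose universal cover is an admissible symmetric space with no Euclidean factor, and let $N'$ be a compact manifold without conjugate points. Every isomorphism $\pi_1(N')\to\pi_1(N)$ that preserves the marked length spectrum is induced by an isometry.
\end{theorem}

Both theorems follow from the next one, in which $\|d\Phi\|^2=\sum_i|d\Phi(e_i)|^2$ is the energy density ($e_i$ an orthonormal basis).

\begin{theorem}
\label{ext}
Let $X$ be an admissible symmetric space of dimension $n$, let $M$ be a complete connected Riemannian manifold of any dimension, and let $Y\subset M$ be nonempty. Suppose that $u:Y\to X$ and $C\geq 0$ satisfy
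$$d(u(y),u(y'))\leq d(y,y')+C\qquad\text{for all }y,y'\in Y.$$
Then there is a Lipschitz map $\Phi:M\to X$ with $d(\Phi(y),u(y))\leq\sqrt n\,C$ on $Y$ and
$$\|d\Phi\|^2\leq n\qquad\text{almost everywhere.}$$
If a group acts isometrically on $M$ and on $X$, preserves $Y$ and commutes with $u$, then $\Phi$ can be chosen equivariant.
\end{theorem}

When $C=0$ the map $\Phi$ extends $u$, and the identity map of $X$ shows that the bound $n$ is sharp. The theorem is a curved analogue of the Kadec--Snobar theorem \cite{K-S}. That Lipschitz maps into $X$ extend with some bounded loss in the Lipschitz constant was shown in \cite{L-P-S}.

The outline of our proof is due to Burago and Ivanov \cite{B-I2}, \cite{B-I3} (see also \cite{R}): extend the Busemann functions one at a time, and return to $X$ by a center of mass construction in the spirit of \cite{B-C-G}. The difficulty is that in higher rank an average of Hessians of Busemann functions can be far from a multiple of the metric. We avoid this by minimizing over a cone of positive quadratic forms rather than over $X$, much as in Lewis' construction of ellipsoids \cite{Le}. The new ingredient is a weighted determinant on this cone whose Hessian dominates the metric of $X$ with exactly the right constant. The passage from an energy bound to rigidity follows the pattern of \cite{Cr-Fa} and \cite{B-I1}.

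Section \ref{defs} describes the representations that we use. It is the only place where the three exceptional types are excluded, and we do not know whether the theorems hold for them. In section \ref{centers} we construct the center of mass and prove Theorem \ref{ext}. Theorem \ref{main} is proved in section \ref{conj} and Theorem \ref{mls} in section \ref{lengths}.

\subsection{Notation and preliminaries}
\label{defs}

In this section $X=G/K$ is an irreducible admissible symmetric space of noncompact type, of dimension $n$ and with base point $o$. We write $\fg=\fk\oplus\fp$ for the Cartan decomposition, $\fa\subset\fp$ for a maximal abelian subspace, and $m_\alpha$ for the multiplicity of a restricted root $\alpha$. See \cite{Kn} for the structure theory and the classification.

\begin{lemma}
\label{rep}
There is an irreducible representation of $\fg$ on a real or complex inner product space $V$, and an orthogonal splitting $V=V_+\oplus V_-$ with $V_\pm\neq0$, such that:
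\begin{enumerate}
\item $\fk$ acts by skew-adjoint operators, and $V_+$ and $V_-$ are irreducible $\fk$-modules;
\item $\fp$ acts by self-adjoint operators that interchange $V_+$ and $V_-$;
\item if $\lambda$ is the highest restricted weight, then $-\lambda$ lies in the Weyl orbit of $\lambda$, and $\sum_{\langle\alpha,\lambda\rangle>0}m_\alpha\alpha=2h\lambda$ for some $h>0$.
\end{enumerate}
\end{lemma}
{\bf Proof:}
If $\fk$ is simple, take the adjoint representation $V=\fk\oplus\fp$. Then $\lambda$ is the highest root. This covers the complex simple algebras, $\mathfrak{sl}(m,\mathbb H)$, $\mathfrak{sl}(m,\R)$ for $m\neq2,4$, and $\mathfrak e_{6(6)}$, $\mathfrak e_{6(-26)}$, $\mathfrak e_{7(7)}$, $\mathfrak e_{8(8)}$, $\mathfrak f_{4(-20)}$.

For $\mathfrak{so}(p,q)$, $\mathfrak{su}(p,q)$ and $\mathfrak{sp}(p,q)$ take the standard representations $\R^p\oplus\R^q$, $\C^p\oplus\C^q$ and $\C^{2p}\oplus\C^{2q}$. This includes $\mathfrak{sl}(2,\R)\cong\mathfrak{so}(2,1)$ and $\mathfrak{sl}(4,\R)\cong\mathfrak{so}(3,3)$. For $\mathfrak{sp}(2m,\R)$ and $\mathfrak{so}^*(2m)$ take the standard representation $\C^m\oplus\overline{\C^m}$, given by the inclusion in $\mathfrak{su}(m,m)$. In all these cases $\lambda=e_1$ in the usual coordinates.

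There remain four algebras, in each of which $\fk=\fk'\oplus\mathfrak{su}(2)$. For them take the smallest nontrivial complex representation, with an inner product invariant under $\fk\oplus i\fp$. It restricts to $\fk$ as follows (see \cite{Sl}):
$$\begin{array}{c|c|l}
\fg&\fk'&V_+\oplus V_-\\ \hline
\mathfrak g_{2(2)}&\mathfrak{su}(2)&7=(3,1)\oplus(2,2)\\
\mathfrak f_{4(4)}&\mathfrak{sp}(3)&26=(14,1)\oplus(6,2)\\
\mathfrak e_{6(2)}&\mathfrak{su}(6)&27=(15,1)\oplus(6,2)\\
\mathfrak e_{7(-5)}&\mathfrak{so}(12)&56=(32,1)\oplus(12,2)
\end{array}$$
The Cartan involution is conjugation by $-1\in SU(2)$, which acts on $V_\pm$ as $\pm1$. This gives 2. Here $\lambda$ is the highest short root. (For the last two rows, restrict to the subalgebra $\mathfrak f_{4(4)}$, which has the same real rank.)

Finally we check 3. Except for $\mathfrak{so}(p,p)$, the weight $\lambda$ is a multiple of a root. The reflection $s_\lambda$ is then in the Weyl group, and $-s_\lambda$ permutes the roots with $\langle\alpha,\lambda\rangle>0$, preserving multiplicities. So their sum is a positive multiple of $\lambda$. For $\mathfrak{so}(p,p)$ these roots are $e_1\pm e_j$, and 3 is clear.
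\qed

From now on we regard $V$ as a real inner product space, and put $p=\dim_\R V_+$ and $q=\dim_\R V_-$. Let $J$ be the operator equal to $\pm1$ on $V_\pm$. We take $G$ to be the connected subgroup of the orthogonal group $O(p,q)$ of $J$ with Lie algebra $\fg$. It is a finite cover of the identity component of the isometry group of $X$.

We use two actions of $G$ on symmetric operators,
$$g\cdot P=gPg^T\qquad\text{and}\qquad g\cdot Q=g^{-T}Qg^{-1},$$
distinguished by the letter used. The pairing $\tr(QP)$ is invariant.

Let $V^\lambda$ be the highest restricted weight space, and let $P_0$ be the orthogonal projection onto it, scaled to have trace $1$. The root spaces with $\langle\alpha,\lambda\rangle\geq0$ annihilate $V^\lambda$, since $\lambda+\alpha$ is longer than $\lambda$. The centralizer of $\fa$ in $K$ fixes $P_0$. So the parabolic subgroup determined by $\lambda$ preserves the ray through $P_0$, and acts on it by the character $e^{2\lambda}$. Hence, if $O=K\cdot P_0$, the cone ${\cal C}=\R_+O$ is $G$-invariant. Let $\nu$ be the $K$-invariant probability measure on $O$.

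By part 3 of Lemma \ref{rep}, the modular character of this parabolic subgroup is $(e^{2\lambda})^h$. Functions on $\cal C$ that are homogeneous of degree $-h$ are therefore densities on the flag manifold. For such a function $\phi$, Borel and bounded on $O$, we thus have
\begin{equation}
\label{inv}
\int_O\phi(g\cdot P)\,d\nu(P)=\int_O\phi(P)\,d\nu(P)\qquad\text{for all }g\in G.
\end{equation}

Since $J$ anticommutes with $\fa$, it carries $V^\lambda$ to $V^{-\lambda}$. So $\tr(JP)=0$ on $\cal C$. Also $JP_0J\in O$, because $-\lambda$ is in the Weyl orbit of $\lambda$. The average of $P$ over $O$ therefore commutes with both $J$ and $K$, and has trace $\frac12$ on each of $V_\pm$. By Schur's lemma,
\begin{equation}
\label{avg}
\int_OP\,d\nu={\rm diag}\Big(\frac1{2p}\,,\frac1{2q}\Big)\qquad\text{on }V_+\oplus V_-.
\end{equation}

For $z=g(o)\in X$ and $P\in\cal C$ define
$$Q_o={\rm diag}\Big(\frac{2q}{p+q}\,,\frac{2p}{p+q}\Big),\qquad Q_z=g\cdot Q_o,\qquad B_P(z)=\log\tr(Q_zP).$$
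Then $B_{g\cdot P}(gz)=B_P(z)$, and $B_P(o)=0$ for $P\in O$. If $g$ is in the unipotent Iwasawa subgroup and $H\in\fa$, then $B_{P_0}(g\exp(H)o)=-2\lambda(H)$. We scale the metric of $X$ so that $|2\lambda|=1$. Each $B_P$ is then a Busemann function, and
\begin{equation}
\label{bus}
|\nabla B_P|=1,\qquad \Delta B_P=\sum_{\langle\alpha,\lambda\rangle>0}m_\alpha\langle\alpha,2\lambda\rangle=h.
\end{equation}

\subsection{Centers of mass and the extension theorem}
\label{centers}

We keep the notation of section \ref{defs} until the proof of Theorem \ref{ext}.

Let $\hat X$ be the symmetric space of $O(p,q)$, that is, the space of $p$-planes in $V$ on which $J$ is positive definite. The orbit $G(V_+)$ is a totally geodesic copy of $X$. Since $X$ is irreducible, we can scale $\hat X$ so that this copy is isometric to $X$. The nearest point projection $\hat X\to X$ is smooth, $G$-equivariant and $1$-Lipschitz.

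Let $\Omega$ be the cone of positive definite symmetric operators on $V$. Each $Q\in\Omega$ can be moved by $O(p,q)$ to a diagonal form ${\rm diag}(a_1,\dots,a_p,b_1,\dots,b_q)$. The numbers $a_i>0$ and $-b_j<0$ are the eigenvalues of $JQ$. Let $\hat\pi(Q)\in\hat X$ be the sum of the eigenspaces of $JQ$ with positive eigenvalue, and let $\pi(Q)$ be its projection to $X$. Define
$$\Pi(Q)=-w_+\sum_i\log a_i-w_-\sum_j\log b_j,\qquad w_+=\frac q{p(p+q)},\quad w_-=\frac p{q(p+q)}.$$
The positive and negative eigenvalues of $JQ$ never meet, so $\hat\pi$, $\pi$ and $\Pi$ are smooth. Moreover $\Pi$ is $O(p,q)$-invariant, $\pi$ is $G$-equivariant, and $\pi(Q_z)=z$.

Since $pw_++qw_-=1$ we have $\Pi(tQ)=\Pi(Q)-\log t$. Since the $a_i$ and $b_j$ are at most the operator norm $\|Q\|$, and their product is $\det Q$, we also have
\begin{equation}
\label{proper}
\Pi(Q)\geq-\log\|Q\|+\min(w_+,w_-)\log\frac{\|Q\|^{p+q}}{\det Q}.
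\end{equation}
Below, $\Pi''$ is the second derivative of $\Pi$ in the linear structure of $\Omega$.

\begin{lemma}
\label{hess}
We have $d\Pi_{Q_o}(\dot Q)=-\int_O\tr(\dot QP)\,d\nu$. At every $Q\in\Omega$ the form $\Pi''$ is positive definite, and
$$\Pi''(\dot Q,\dot Q)\geq\frac{1+h}n\,|d\pi(\dot Q)|^2.$$
\end{lemma}
{\bf Proof:}
We first compute at a diagonal point $Q={\rm diag}(a,b)$, where $a$ and $b$ are the two diagonal blocks. Write
$$Q_t=Q+t\dot Q,\qquad\dot Q=\begin{pmatrix}E_+&E\\E^T&E_-\end{pmatrix}.$$
We have $\hat\pi(Q_t)=e^{\xi_t}V_+$, where $\xi_t$ is symmetric with zero diagonal blocks and $\xi_0=0$. Let $Z$ be the upper right block of its derivative at $t=0$. The operator $e^{\xi_t}Q_te^{\xi_t}$ is block diagonal. To first order this says that
$$E_{ij}=-(a_i+b_j)Z_{ij}.$$
The upper left block of the same operator is $a+tE_++t^2W+O(t^3)$, where
$$W=\tfrac12(ZZ^Ta+aZZ^T)+ZbZ^T+ZE^T+EZ^T.$$
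Thus $W_{ii}=-\sum_j(a_i+b_j)Z_{ij}^2$, and similarly for the lower right block. Now $\Pi(Q_t)$ is $-w_+\log\det$ of the upper block plus $-w_-\log\det$ of the lower one. So
$$d\Pi(\dot Q)=-w_+\tr(a^{-1}E_+)-w_-\tr(b^{-1}E_-).$$
At $Q_o$ we have $w_+/a_i=1/2p$ and $w_-/b_j=1/2q$, so the first claim follows from (\ref{avg}). The second derivative is
\begin{eqnarray*}
\Pi''(\dot Q,\dot Q)&=&w_+\tr\big((a^{-1}E_+)^2\big)+w_-\tr\big((b^{-1}E_-)^2\big)\\
&&+\ 2\sum_{i,j}\Big(\frac{w_+}{a_i}+\frac{w_-}{b_j}\Big)(a_i+b_j)Z_{ij}^2.
\end{eqnarray*}
This is positive definite. By the Cauchy--Schwarz inequality it is at least $2(\sqrt{w_+}+\sqrt{w_-})^2\sum Z_{ij}^2$, which equals $\kappa|d\hat\pi(\dot Q)|^2$ for a constant $\kappa$. By $O(p,q)$-invariance, at every point of $\Omega$ we get
$$\Pi''(\dot Q,\dot Q)\geq\kappa|d\hat\pi(\dot Q)|^2\geq\kappa|d\pi(\dot Q)|^2.$$

It remains to find $\kappa$. Let $z(t)$ be the geodesic of $X$ with initial vector $\xi\in T_oX$, and let $\dot Q$ and $\ddot Q$ be the derivatives of $Q_{z(t)}$ at $t=0$. For this $\dot Q$ we have $E_\pm=0$. At $Q_o$ we have $a_i/b_j=q/p=\sqrt{w_+/w_-}$, which is the case of equality in the Cauchy--Schwarz inequality. Hence $\Pi''(\dot Q,\dot Q)=\kappa|\xi|^2$. On the other hand $\Pi(Q_{z(t)})$ is constant, so
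$$\Pi''(\dot Q,\dot Q)=-d\Pi(\ddot Q)=\int_O\tr(\ddot QP)\,d\nu=\int_O\big(dB_P(\xi)^2+{\rm Hess}\,B_P(\xi,\xi)\big)\,d\nu.$$
Taking the trace over $\xi$ and using (\ref{bus}) gives $n\kappa=1+h$.
\qed

Let $\cal F$ be the set of Borel functions $f$ on $\cal C$ that are bounded on $O$ and satisfy $f(tP)=f(P)+\log t$. By restriction we identify $\cal F$ with the Banach space of bounded Borel functions on $O$, with the supremum norm. The group $G$ acts on $\cal F$. For each $z\in X$ the function $B(z):P\mapsto B_P(z)$ lies in $\cal F$.

\begin{proposition}
\label{center}
There is a smooth $G$-equivariant map $\Psi:{\cal F}\to X$ with $\Psi(B(z))=z$ for all $z$ and with the following property. For each $f\in\cal F$ there is a probability measure $\mu_f$ on $O$, with bounded density with respect to $\nu$, such that
$$|d\Psi_f(\dot f)|^2\leq n\int_O\dot f^2\,d\mu_f\qquad\text{for all }\dot f.$$
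In particular $\Psi$ is $\sqrt n$-Lipschitz.
\end{proposition}
{\bf Proof:}
Put $s=h+2$, and for $Q\in\Omega$ let
$$I_f(Q)=\Pi(Q)+\frac1s\int_O\tr(QP)^s\,e^{-(s+h)f(P)}\,d\nu(P).$$
The integrand is homogeneous of degree $-h$ in $P$. So $I_{g\cdot f}(g\cdot Q)=I_f(Q)$ by (\ref{inv}).

By (\ref{avg}) and Jensen's inequality the integral is at least a positive constant (depending on $f$) times $\|Q\|^s$. Together with (\ref{proper}), this shows that the sublevel sets of $I_f$ are compact subsets of $\Omega$. The integral is convex in $Q$, so by Lemma \ref{hess} the second derivative of $I_f$ is positive definite. Hence $I_f$ has a unique critical point $Q=Q(f)$, which is smooth in $f$ by the implicit function theorem. It is characterized by
\begin{equation}
\label{crit}
d\Pi_Q(S)+\int_O\tr(SP)\tr(QP)^{s-1}e^{-(s+h)f}\,d\nu=0\quad\text{for all symmetric }S.
\end{equation}

Define
$$\Psi(f)=\pi(Q(f)),\qquad d\mu_f=\tr(QP)^se^{-(s+h)f}\,d\nu.$$
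The map $\Psi$ is equivariant. Taking $S=Q$ in (\ref{crit}) shows that $\mu_f$ has mass $1$. If $f=B(o)$ then $f=0$ on $O$, and $Q_o$ solves (\ref{crit}) by Lemma \ref{hess}. So $\Psi(B(o))=o$, and $\Psi(B(z))=z$ by equivariance.

Now differentiate (\ref{crit}) in the direction $\dot f$, with $S$ fixed. Let $\dot Q$ be the derivative of $Q(f)$, put $\eta(P)=\tr(\dot QP)/\tr(QP)$, and then take $S=\dot Q$. We get
$$\Pi''(\dot Q,\dot Q)+(s-1)\int_O\eta^2\,d\mu_f=(s+h)\int_O\eta\dot f\,d\mu_f.$$
Our choice of $s$ gives $s-1=1+h$ and $s+h=2(1+h)$. Therefore
$$\Pi''(\dot Q,\dot Q)=(1+h)\int_O\big(\dot f^2-(\dot f-\eta)^2\big)\,d\mu_f\leq(1+h)\int_O\dot f^2\,d\mu_f.$$
By Lemma \ref{hess} the left side is at least $\frac{1+h}n|d\Psi_f(\dot f)|^2$.
\qed

\noindent
{\bf Proof of Theorem \ref{ext}:}
First let $X$ be irreducible and of noncompact type. Scaling $M$, $X$ and $C$ by a common factor does not affect the statement, so we may assume (\ref{bus}). For $x\in M$ and $P\in\cal C$ put
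$$f_x(P)=\inf_{y\in Y}\big(B_P(u(y))+d(x,y)\big).$$
The hypothesis on $u$ gives, for every $y\in Y$,
$$B_P(u(y))-d(x,y)-C\leq f_x(P)\leq B_P(u(y))+d(x,y).$$
Since $f_x$ is upper semicontinuous in $P$, it follows that $f_x\in\cal F$ and that $\|f_y-B(u(y))\|_\infty\leq C$ for $y\in Y$. Clearly $\|f_x-f_{x'}\|_\infty\leq d(x,x')$. So $\Phi(x)=\Psi(f_x)$ is Lipschitz, and $d(\Phi(y),u(y))\leq\sqrt n\,C$ on $Y$.

By the theorems of Rademacher and Fubini, almost every $x\in M$ has the following property: for $\nu$-almost every $P$, the function $x'\mapsto f_{x'}(P)$ is differentiable at $x$, with gradient $G_P$ of length at most $1$. Fix such an $x$ at which $\Phi$ is differentiable, and let $e\in T_xM$. The difference quotients of $f_x$ in the direction $e$ are uniformly bounded, so they converge to $\langle G_P,e\rangle$ in $L^2(\mu_{f_x})$. Since $\Psi$ is differentiable at $f_x$, Proposition \ref{center} gives
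$$|d\Phi(e)|^2\leq n\int_O\langle G_P,e\rangle^2\,d\mu_{f_x}(P).$$
Summing over an orthonormal basis yields $\|d\Phi\|^2\leq n$.

If $X=\R^n$ we argue in the same way. We use the linear functions $\langle\omega,\cdot\rangle$, $\omega\in S^{n-1}$, in place of the $B_P$, and take $\Psi(f)=n\int f(\omega)\,\omega\,d\omega$, where $d\omega$ is the uniform probability measure. The estimate of Proposition \ref{center} is then Bessel's inequality.

For general $X$, apply the above to the component of $u$ in each de Rham factor. Energy densities, squared distances and dimensions all add, so the resulting map $\Phi_0$ satisfies both bounds.

Finally, suppose that a group $\Ga$ acts as in the statement. Let $\Ga_0$ be the subgroup that acts on $X$ through the identity component of the isometry group. It is normal and of finite index, and $\Phi_0$ is $\Ga_0$-equivariant by construction. The finitely many maps $\ga^{-1}\circ\Phi_0\circ\ga$, $\ga\in\Ga/\Ga_0$, all satisfy both bounds. Let $\Phi$ be their pointwise Riemannian center of mass, which is $\Ga$-equivariant. In nonpositive curvature the distance between the centers of mass of two $k$-tuples is at most the mean distance between corresponding points \cite{St}. So $\Phi$ satisfies both bounds as well.
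\qed

\begin{remark}
Only the estimate on the energy density used that $M$ is a manifold. The same proof shows that a $1$-Lipschitz map from a subset of any metric space to an admissible $X$ extends to a $\sqrt n$-Lipschitz map of the whole space.
\end{remark}

\subsection{Geodesic conjugacies}
\label{conj}

Let $N=X/\Ga$ be compact, with $X$ admissible of dimension $n$. Let $N'=M/\Ga$ be a compact Riemannian manifold of the same dimension, with universal cover $M$, whose fundamental group has been identified with $\Ga$. Since $X$ is contractible, there is a smooth equivariant map $u:M\to X$. Any two continuous equivariant maps are at bounded distance from each other.

\begin{proposition}
\label{drift}
Assume that
\begin{enumerate}
\item[(a)] for some $C$ we have $d(u(x),u(x'))\leq d(x,x')+C$ for all $x,x'\in M$;
\item[(b)] every unit speed geodesic $c$ of $M$ has $\displaystyle\liminf_{t\to\infty}\frac{d(u(c(0)),u(c(t)))}t\geq1$.
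\end{enumerate}
Then there is an equivariant isometry $M\to X$.
\end{proposition}
{\bf Proof:}
By (a) and Theorem \ref{ext} there is an equivariant Lipschitz map $\Phi:M\to X$ with $\|d\Phi\|^2\leq n$ almost everywhere. It is at bounded distance from $u$, so it also satisfies (b).

For $v\in S^1M$ let $c_v$ be the corresponding geodesic, and put
$$\delta_t(v)=d\big(\Phi(c_v(0)),\Phi(c_v(t))\big).$$
Both $\delta_t(v)$ and $|d\Phi(v)|$ descend to $S^1N'$. We integrate over $S^1N'$ with respect to the Liouville probability measure, which is invariant under the geodesic flow $g_t$.

The triangle inequality gives $\int\delta_{kt}\leq k\int\delta_t$ for all positive integers $k$. Letting $k\to\infty$ and using (b) and Fatou's lemma, we get $\int\delta_t\geq t$.

On the other hand, by Fubini's theorem almost every geodesic spends almost all of its time at points where $\Phi$ is differentiable. So for almost every $v$,
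\begin{equation}
\label{len}
\delta_t(v)\leq\int_0^t|d\Phi(g_\tau v)|\,d\tau.
\end{equation}
Since $\dim M=n$, the mean of $|d\Phi(v)|^2$ over a unit tangent sphere is $\|d\Phi\|^2/n\leq1$. Hence
$$1\leq\frac1t\int\delta_t\leq\int|d\Phi(v)|\leq\Big(\int|d\Phi(v)|^2\Big)^{1/2}\leq1.$$
Equality holds throughout, so $|d\Phi(v)|=1$ for almost every $v$. Then (\ref{len}) gives $\delta_t\leq t$ almost everywhere, and $\int\delta_t=t$ gives $\delta_t=t$ almost everywhere. By continuity $\delta_t(v)=t$ for all $v$ and all $t>0$.

Applying this to minimizing segments, we see that $\Phi$ preserves distances. Its image is open by invariance of domain, and closed because $M$ is complete. So $\Phi$ is an isometry onto $X$.
\qed

\noindent
{\bf Proof of Theorem \ref{main}:}
Let $F:S^1N'\to S^1N$ be a conjugacy. It is a homeomorphism, so $\dim N'=n$. Since $n\geq3$, the base point projections $b$ identify the fundamental groups of the sphere bundles with those of $N'$ and $N$. Thus $F$ identifies $\pi_1(N')$ with $\Ga$, and lifts to an equivariant conjugacy $\tilde F:S^1M\to S^1X$.

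As in \cite{Cr3}, $\tilde F$ distorts distances by a bounded amount. Indeed, the function $v\mapsto d(u(b(v)),b(\tilde F(v)))$ is continuous and $\Ga$-invariant, hence bounded by some $D$. Every geodesic of $X$ minimizes, so for every unit speed geodesic $c$ of $M$ and every $t\geq0$,
$$t-2D\leq d(u(c(0)),u(c(t)))\leq t+2D.$$
The left inequality gives (b). The right one, applied to minimizing segments, gives (a). The isometry provided by Proposition \ref{drift} descends to an isometry $N'\to N$.
\qed

\subsection{The marked length spectrum}
\label{lengths}

We now take $N=X/\Ga$ and $N'=M/\Ga$ as in Theorem \ref{mls}. The hypothesis says that each $\ga\in\Ga$ has the same minimal displacement $L(\ga)$ on $X$ and on $M$. As $N'$ has no conjugate points, $M$ is contractible and all of its geodesics minimize. So $N'$ is homotopy equivalent to $N$, and has dimension $n$. We choose smooth equivariant maps $u:M\to X$ and $u':X\to M$. They are Lipschitz, and their compositions are at bounded distance from the identity maps.

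We will verify (a) and (b) of Proposition \ref{drift}. The main point is (b). In higher rank the shortest loop of $N'$ in a class $\ga$ might a priori lie over a distant part of the flat of $\ga$, and we use the absence of conjugate points to find almost shortest loops over every part of it.

Let $\Ga_0\subset\Ga$ be the finite index subgroup lying in the identity component of the isometry group of $X$. It is Zariski dense there, by the Borel density theorem. An element $\ga\in\Ga_0$ is {\it loxodromic} if it translates a maximal flat $X_\ga$ by a regular vector. In that case $X_\ga$ is the minimal displacement set of $\ga$, and the centralizer $Z(\ga)\subset\Ga_0$ acts freely and cocompactly on it.

We use the theorem of Abels, Margulis and Soifer \cite{A-M-S} (see also \cite{Be}) in the following form. There is a finite set $\Sigma\subset\Ga_0$ such that, for every $\ga\in\Ga_0$, some $\ga\sigma$ with $\sigma\in\Sigma$ is loxodromic and has its pair of attracting and repelling chambers in a fixed compact set of pairs of opposite chambers. Equivalently, the flat of $\ga\sigma$ meets a fixed ball about a base point $o\in X$.

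\begin{lemma}
\label{close}
There is an $R$ such that for all $y,y'\in X$ there are a loxodromic $\ga\in\Ga_0$ and a point $z\in X_\ga$ with $d(y,z)\leq R$ and $d(y',\ga z)\leq R$.
\end{lemma}
{\bf Proof:}
Choose $\ga_1,\ga_2\in\Ga_0$ with $\ga_1o$ and $\ga_2o$ within the diameter of $X/\Ga_0$ of $y$ and $y'$. Choose $\sigma\in\Sigma$ so that $\ga_1^{-1}\ga_2\sigma$ is loxodromic and its flat contains a point $z_0$ of the fixed ball. Take $\ga=\ga_2\sigma\ga_1^{-1}$ and $z=\ga_1z_0$.
\qed

The first part of the next proof uses a standard property of manifolds without conjugate points; see \cite{C-S} and \cite{I-K}.

\begin{lemma}
\label{over}
If $\ga\in\Ga_0$ is loxodromic and $z\in X_\ga$, then there is an $x\in M$ such that $d(x,\ga x)\leq L(\ga)+1$ and $z$ is the point of $X_\ga$ nearest to $u(x)$.
\end{lemma}
{\bf Proof:}
The function $D(x)=d(x,\ga x)$ on $M$ is smooth and $Z(\ga)$-invariant. At a critical point $x$, the segment from $x$ to $\ga x$ extends to a $\ga$-invariant geodesic. This geodesic minimizes, so $D(x)=\lim d(x,\ga^kx)/k\leq L(\ga)$. Thus $L(\ga)$ is the only critical value.

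Next, $D$ is proper on $M/Z(\ga)$. Indeed, write a point of a given sublevel set as $\beta x_0$, with $\beta\in\Ga_0$ and $x_0$ in a fixed compact set. There are only finitely many possibilities for $\beta^{-1}\ga\beta$, so $\beta$ lies in one of finitely many cosets of $Z(\ga)$.

It follows that, for large $t$, the downward gradient flow $\varphi_t$ of $D$ carries the cocompact set $u'(X_\ga)$ into $\{D\leq L(\ga)+1\}$. Compose $u\circ\varphi_t\circ u'$ with the nearest point projection to $X_\ga$. This gives a $Z(\ga)$-equivariant map of $X_\ga$ to itself. The induced map of the closed manifold $X_\ga/Z(\ga)$ is homotopic to the identity along straight lines, so it is onto. Hence the map of $X_\ga$ is onto, which proves the lemma.
\qed

\begin{lemma}
\label{near}
Let $\ga_i$ be loxodromic elements with $L(\ga_i)\to\infty$, whose translation directions lie in a compact subset of the open Weyl chamber. If $y_i\in X$ and $d(y_i,\ga_iy_i)\leq L(\ga_i)+O(1)$, then $d(y_i,X_{\ga_i})=o(L(\ga_i))$.
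\end{lemma}
{\bf Proof:}
Suppose that $d(y_i,X_{\ga_i})\geq\epsilon L(\ga_i)$ along a subsequence, and let $z_i\in X_{\ga_i}$ be nearest to $y_i$. The displacement function is convex, so after moving $y_i$ toward $z_i$ we may assume that $d(y_i,z_i)=\epsilon L(\ga_i)$.

Rescale $X$ by $1/L(\ga_i)$ and take an ultralimit based at $z_i$. By \cite{K-L} the limit is a Euclidean building with the same Weyl group as $X$, and the flats $X_{\ga_i}$ converge to an apartment $A$. The $\ga_i$ converge to an isometry that translates $A$ by a regular unit vector. The limit $y$ of the $y_i$ is displaced by at most $1$, so it lies on an axis of this isometry. That axis is parallel to a regular line of $A$, and all such parallels lie in $A$ \cite{K-L}. But $d(y,A)=\epsilon$, a contradiction.
\qed

\noindent
{\bf Proof of Theorem \ref{mls}:}
Given $x,x'\in M$, apply Lemma \ref{close} to $u(x)$ and $u(x')$. Then $u(\ga x)$ is within $2R$ of $u(x')$, so $d(\ga x,x')$ is uniformly bounded. Hence
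$$d(u(x),u(x'))\leq L(\ga)+2R\leq d(x,\ga x)+2R\leq d(x,x')+C,$$
which is (a).

Since the geodesics of $M$ minimize, (b) will follow if we show that
$$\limsup_{d(y,y')\to\infty}\frac{d(u'(y),u'(y'))}{d(y,y')}\leq1.$$
Suppose instead that $T_i=d(y_i,y_i')\to\infty$ and $d(u'(y_i),u'(y_i'))\geq(1+2\epsilon)T_i$ for some $\epsilon>0$. Choose a maximal flat containing $y_i$ and $y_i'$, and a closed Weyl chamber in it containing $y_i'-y_i$. Move $y_i'$ by a small fixed multiple of $T_i$ in the direction of the barycenter of that chamber. Since $u'$ is Lipschitz, after updating $T_i$ we may assume that
\begin{equation}
\label{contra}
d(u'(y_i),u'(y_i'))\geq(1+\epsilon)T_i,
\end{equation}
and that the directions of the segments $[y_i,y_i']$ lie in a compact subset of the open chamber.

Let $\ga_i$ and $z_i$ be given by Lemma \ref{close} for the pair $y_i,y_i'$. The chamber-valued distance is Lipschitz in its endpoints. So $L(\ga_i)=T_i+O(1)$, and for large $i$ the translation directions of the $\ga_i$ also lie in a compact subset of the open chamber.

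Let $x_i\in M$ be given by Lemma \ref{over} for $\ga_i$ and $z_i$. By (a), $\ga_i$ displaces $u(x_i)$ by at most $L(\ga_i)+1+C$. Lemma \ref{near} then gives $d(u(x_i),z_i)=o(T_i)$, and hence $d(x_i,u'(z_i))=o(T_i)$. Therefore
\begin{eqnarray*}
d(u'(y_i),u'(y_i'))&\leq&d(u'(z_i),\ga_iu'(z_i))+O(1)\\
&\leq&d(x_i,\ga_ix_i)+o(T_i)\ \leq\ T_i+o(T_i).
\end{eqnarray*}
This contradicts (\ref{contra}), so (b) holds. Proposition \ref{drift} now gives a $\Ga$-equivariant isometry $M\to X$. It descends to an isometry $N'\to N$ inducing the given isomorphism.
\qed

\end{document}
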